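# Two-dimensional gravity water waves one eighth of a derivative above scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness for two-dimensional deep gravity water waves with free surface in $H^{13/8}$ and boundary velocity in $H^{9/8}$. The data may be large, and the vorticity may be any constant. This halves the distance to scaling in the theorems of Ai–Ifrim–Tataru and Wan and removes their smallness assumptions. The solutions obey the Strichartz estimate of the linear flow without loss, and they depend on the data in a Lipschitz way in a weaker norm. We show that such Lipschitz dependence fails at every lower regularity.

## 1. Results

Let $P$ and $\bar P$ be the projections onto negative and positive frequencies on $\mathbb R$. A function is *holomorphic* if its spectrum lies in $(-\infty,0]$, and *antiholomorphic* if its conjugate is holomorphic.

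Let $g>0$ be the gravity and $\gamma\in\mathbb R$ the constant vorticity. In conformal coordinates the free surface is $Z=\alpha+W$ and the conjugate velocity on it is $V=R+\gamma\operatorname{Im}W$, with $W,R$ holomorphic. Put
$$\zeta=\frac1{Z_\alpha},\qquad v=R-\frac{i\gamma}2W,\qquad \langle f,k\rangle=\frac1{2\pi}\int\frac{\delta f\,\delta k}{h^2}\,dh,\qquad \delta f=f(\alpha+h)-f(\alpha).$$
The water wave equations are
$$D_tZ=\bar V,\qquad D_tV=i(g-a\zeta),\qquad D_t=\partial_t+b\partial_\alpha, \tag{1.1}$$
$$b=2\operatorname{Re}P(v\bar\zeta),\qquad a=g+\langle v,\bar v\rangle+a_0,\qquad a_0=\gamma\operatorname{Re}R-\tfrac{\gamma^2}4\langle W,\bar W\rangle .$$
By (2.5) below, this is the system of [IT1, Wan], with $b=\underline b$ and $a=g+\underline a$.

Let $X^s$ be the space of holomorphic pairs $U=(W,R)\in H^{s+1}\times H^{s+1/2}$. The index $s$ is that of [AIT, Wan], and scaling corresponds to $s=1/2$. We call $U$ *admissible* if
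$$\inf_{\operatorname{Im}\alpha\le0}|Z_\alpha|>0,\qquad \inf a>0.$$
The second condition is the Taylor sign condition, which is automatic for $\gamma=0$. By *smooth data* we mean data with Fourier transform in $C_c^\infty(-\infty,0)$. They are dense in each $X^s$.

The known local well-posedness results are the following.

| Vorticity | Regularity | Size of data | Reference |
|---|---|---|---|
| zero | $s>1$, then $s=1$ | large | [ABZ1], [HIT] |
| zero | $s>23/24$, then $s>7/8$ | large | [ABZ2], [Ai] |
| zero | $s\ge3/4$ | small critical norm | Ai–Ifrim–Tataru [AIT] |
| constant | $s=1$ | large | Ifrim–Tataru [IT1] |
| constant | $s\ge3/4$ | small critical norms | Wan [Wan] |

An improvement by Strichartz estimates is announced in [AIT], but to our knowledge none has appeared. The recent work [IPT] treats fluids of dimension at least three and leaves dimension two to future work.

**Theorem 1.** Let $U_*\in X^{5/8}$ be admissible. There are $T>0$ and a neighbourhood $\mathcal U$ of $U_*$ in $X^{5/8}$ such that all solutions with smooth data in $\mathcal U$ exist on $[0,T]$. The solution map extends uniquely to a continuous map $\mathcal U\to C([0,T];X^{5/8})$, whose values are admissible solutions of (1.1). Moreover:

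(a) For $5/8\le s<1$ the map is continuous from $\mathcal U\cap X^s$ to $C([0,T];X^s)$.

(b) The lossless Strichartz estimate holds:
$$\|W_\alpha\|_{L^4_tB^{1/4}_{\infty,2}}+\|R\|_{L^4_tB^{3/4}_{\infty,2}}\le C.$$

(c) Any two of these solutions satisfy $\sup_t\|U(t)-U'(t)\|_{X^{-9/8}}\le C\|U(0)-U'(0)\|_{X^{-9/8}}$.

Here $T$ and $C$ depend only on $g$, $\gamma$, a bound for $\|U_*\|_{X^{5/8}}$, and lower bounds for the two infima.

The exponent $5/8$ is optimal for well-posedness with weak Lipschitz dependence.

**Theorem 2.** Let $g=1$, $\gamma=0$ and $s<5/8$. There are smooth solutions $U_j,U_j'$ on $[0,T_j]$, with $T_j\to0$ and $U_j(0),U_j'(0)\to0$ in $X^s$, such that for every $\sigma\in\mathbb R$
$$\frac{\|U_j(T_j)-U_j'(T_j)\|_{X^\sigma}}{\|U_j(0)-U_j'(0)\|_{X^\sigma}}\to\infty .$$

**Corollary 3.** If $\gamma=0$ and $\|U(0)\|_{X^{5/8}}\le\epsilon\ll1$, the solution exists for a time $\gtrsim\epsilon^{-4}$.

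Zheng [Zh] obtained this lifespan for $s\gg1$. As in [AIT, Wan], uniqueness of rough solutions means uniqueness as limits of smooth ones. We treat only the real line, with $W,R\in L^2$. Theorem 2 does not exclude merely continuous dependence for $1/2<s<5/8$.

**Method.** The proof has three parts.

1. We use the coordinate $dx=a|Z_\alpha|^2d\alpha$. An exact identity shows that the gradient of the transport velocity in this coordinate is cubic, up to smoother terms.
2. We show that $P|\zeta|^2$ and $Pb$ are normal form variables. This gives a short large-data proof of energy estimates of the balanced type introduced in [AIT].
3. The coefficients are still too rough for a wave packet argument. We split them according to their pointwise size and remove the large part with a bilinear estimate.

Projected variables such as $Pb$ occur in Wu's work [Wu]. Local smoothing was used to prove Strichartz estimates for water waves in [Ai]. Our bilinear estimate is an interaction Morawetz estimate in the manner of [PV, IT3], and the wave packet step follows the method of [KT].

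Besides standard harmonic analysis, Theorem 1 uses only the following result.

**Smooth theory** ([IT1, Theorem 1], [HIT]). Admissible smooth data have unique local $H^\infty$ solutions, which depend on the data in a Lipschitz way in a low norm. A solution continues as long as it stays uniformly admissible and the pointwise control norms of [IT1] stay bounded. Those norms are controlled by the $X^1$ norm.

As usual, interpolation with the higher bounds shows that these solutions are differentiable along smooth one-parameter families of data.

## 2. Tools

The letters $\lambda,\mu,\nu$ denote dyadic numbers $\ge1$. The multiplier $S_\mu$ equals $1$ for $|\xi|\le\mu$ and vanishes for $|\xi|\ge2\mu$. Put $f_1=S_1f$ and $f_\mu=(S_\mu-S_{\mu/2})f$. Write $f^-=Pf$, $f^+=\bar Pf$, $C^r=B^r_{\infty,\infty}$ and $\mathcal C^r=B^r_{\infty,2}$.

Functions such as $\zeta$ and $a$ are a constant plus an $L^2$ function. The constant is ignored by $P$, by $\bar P$ and in Sobolev norms. Whenever we measure a projected function in $C^r$ or $\mathcal C^r$, its lowest block is estimated in $L^2$. We do not comment on this again.

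### Products and commutators

If $k$ is antiholomorphic, then $P(fk)=\sum_\mu P(f_\mu S_{4\mu}k)$, and the $\mu$-th term has spectrum in $[-2\mu,0]$. Hence, for $\sigma,r>0$ and $Y\in\{H,C,\mathcal C\}$,
$$\begin{gathered}\|P(fk)\|_{Y^\sigma}\lesssim\|f\|_{Y^\sigma}\|k\|_\infty,\qquad \|P(fk)\|_{Y^\sigma}\lesssim\|f\|_{Y^{\sigma+r}}\|k\|_{C^{-r}},\\ \|P(fk)\|_{H^\sigma}\lesssim\|f\|_{C^{\sigma+r}}\|k\|_{H^{-r}}.\end{gathered}\tag{2.1}$$
We also use the conjugate statements.

Let $Q_\lambda$ have symbol $\phi(\xi/\lambda)$ with $\phi\in C_c^\infty(\mathbb R\setminus0)$, and let $0<r<1$, $r'>0$. The kernel of $Q_\lambda$ and Bony's decomposition give the standard bounds
$$\|[Q_\lambda,c]\|_{L^p\to L^p}\lesssim\lambda^{-r}\|c\|_{C^r},\qquad \|[Q_\lambda,\beta\partial]\|_{L^2\to L^2}\lesssim\|\beta'\|_\infty,\tag{2.2}$$
$$\|\lambda^\sigma[Q_\lambda,c]f\|_{\ell^2L^2}\lesssim\|c\|_{C^r}\|f\|_{H^{\sigma-r}}+\|c\|_{H^{\sigma+r'}}\|f\|_{C^{-r'}}\quad(\sigma>0),\tag{2.3}$$
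$$\|\lambda^\sigma[Q_\lambda,\beta]f'\|_{\ell^2L^2}\lesssim\|\beta'\|_{C^{1/4}}\|f'\|_{H^{\sigma-1}}\quad(-\tfrac14<\sigma\le1).\tag{2.4}$$
The last term in (2.3) is not needed if $\sigma<r$.

### Difference forms

Define
$$\langle f,k,l\rangle=\frac1{2\pi}\int\frac{\delta f\,\delta k\,\delta l}{h^2}dh,\qquad [f,k;l]=\frac1{2\pi}\int\frac{\delta f\,\delta k}{h^2}\,l(\alpha+h)\,dh .$$
The form $\langle\cdot,\cdot\rangle$ has symbol $\frac12(|\xi|+|\eta|-|\xi+\eta|)$. So it vanishes on two holomorphic functions and on two antiholomorphic functions. For $f$ holomorphic and $k$ antiholomorphic,
$$i\langle f,k\rangle=P(fk')-\bar P(f'k)=P(fk)'-f'k.\tag{2.5}$$
For arbitrary functions, the product rule for $\delta$ and an integration by parts in $h$ give
$$\langle fk,l\rangle=f\langle k,l\rangle+k\langle f,l\rangle+\langle f,k,l\rangle=f\langle k,l\rangle+[f,l;k],\tag{2.6}$$
$$[f,k;l']+[f,l;k']+[k,l;f']=\frac1\pi\int\frac{\delta f\,\delta k\,\delta l}{h^3}dh.\tag{2.7}$$
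From (2.6),
$$D_t\langle f,k\rangle=\langle D_tf,k\rangle+\langle f,D_tk\rangle-[b,k;f']-[b,f;k'].\tag{2.8}$$
If $f$ is holomorphic and $k$ antiholomorphic, then $D_tk-i\langle b,k\rangle$ is antiholomorphic by (2.5), and
$$PD_tP(fk)=P(kD_tf)+P\big(f\,(D_tk-i\langle b,k\rangle)\big)-iP\langle f,b^-,k\rangle .\tag{2.9}$$
Indeed, the left side equals $PD_t(fk)-iP\langle b^-,fk\rangle$ by (2.5), and we expand by (2.6).

Let $\kappa_\ell$ be the Poisson kernel of width $\ell\ge0$, with $\kappa_0$ the Dirac mass. We write $\operatorname{Av}f$ for any expression $\int\kappa_\ell*|f|\,dm(\ell)$, where $m$ is a probability measure independent of time. An average of an average is an average. Up to constants, the notion is invariant under bi-Lipschitz changes of variable.

A function with spectrum in $|\xi|\lesssim\mu$ satisfies $|f|+\mu^{-1}|f'|\lesssim\kappa_{1/\mu}*|f|$. Splitting at $|h|=1/\mu$, we get
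$$\int|\delta f_\mu|^j|h|^{-1-jr}dh\lesssim\mu^{jr}\operatorname{Av}(|f_\mu|^j),\qquad j=1,2,\quad 0<r<1.\tag{2.10}$$

We often *telescope* a multilinear form as $\mathcal T=\sum_\mu\mathcal T^{(\mu)}$. In each term of $\mathcal T^{(\mu)}$ one argument, the *top* one, is replaced by its block at frequency $\mu$. The others are truncated by $S_\mu$ or $S_{\mu/2}$. Then $\mathcal T^{(\mu)}$ has spectrum in $|\xi|\lesssim\mu$, so norms of positive regularity are bounded by the corresponding weighted norms of the pieces.

For $0<r\le3/4$ we have $|\delta S_\mu f|\lesssim\mu^{7/8-r}|h|^{7/8}\|f\|_{C^r}$. Thus (2.10) gives
$$|\langle f,k\rangle^{(\mu)}|\lesssim\mu^{1-r}\big(\|f\|_{C^r}\operatorname{Av}k_\mu+\|k\|_{C^r}\operatorname{Av}f_\mu\big).\tag{2.11}$$
By Cauchy–Schwarz in $dh/|h|$,
$$\|\langle f,k\rangle\|_\infty\lesssim\|f\|_{\mathcal C^{3/4}}\|k\|_{\mathcal C^{1/4}},\qquad \|\langle f,k,l\rangle\|_p\lesssim\|f\|_{\mathcal C^{3/4}}\|k\|_{\mathcal C^{1/4}}\|l\|_p.\tag{2.12}$$

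### Changes of variable

Let $x\mapsto\alpha(x)$ be increasing and bi-Lipschitz. For $\lambda\ge2$, let $\Delta_\lambda=\Delta_\lambda^-+\Delta_\lambda^+$ be the dyadic block **in the variable $x$**, split by the sign of the frequency. The symbols $P$, $f^\pm$, $f_\mu$ and the word "holomorphic" always refer to $\alpha$.

**Lemma 4.** Let $0<r<1$ and let $f$ be antiholomorphic. Then
$$\|\lambda^\sigma\Delta^-_\lambda f\|_{\ell^2L^2}\lesssim\|\alpha_x\|_{C^r}\|f\|_{H^{\sigma-r}},\qquad0<\sigma\le1 .$$
For $0<\sigma<1$ the same gain holds in the scales $C^\sigma$ and $\mathcal C^\sigma$. The block $f_1$ enters only through its derivative. The conjugate statements hold for $\Delta_\lambda^+$ and holomorphic $f$.

*Proof.* The chain rule handles $f_1$. For $\mu\ge2$ the map $f_\mu\mapsto\Delta_\lambda^-f_\mu$ has kernel
$$\alpha_x(y)\int\lambda\phi(\lambda(x-z))\ \mu\tilde\phi\big(\mu(\alpha(z)-\alpha(y))\big)\,dz,$$
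where $\phi$ and $\tilde\phi$ are Schwartz functions with negative and positive spectrum respectively. The integral vanishes if $\alpha(z)$ is replaced by an increasing affine function of $z$.

Subtract the integral formed with the tangent line at $z_0$, taking $z_0=x$ if $\mu\le\lambda$ and $z_0=y$ otherwise. The error in $\alpha(z)$ is $O(\|\alpha_x\|_{C^r}|z-z_0|^{1+r})$. Schur's test gives
$$\|\Delta_\lambda^-f_\mu\|_p\lesssim\|\alpha_x\|_{C^r}\max(\lambda,\mu)^{-r}\min(1,\mu/\lambda)\|f_\mu\|_p .$$
This sums for $0<\sigma<1+r$. ∎

## 3. The structure of the equations

In Sections 3–6, $U$ is a smooth solution on $[0,T]$, $T\le1$, and $5/8\le s\le1$. Put
$$N_s(t)=1+\|U\|_{X^s},\qquad B(t)=1+\|W_\alpha\|_{\mathcal C^{1/4}}+\|R\|_{\mathcal C^{3/4}},\qquad\rho=|\zeta|^2 .$$
We assume
$$N_{5/8}\le K,\qquad \inf_{\operatorname{Im}\alpha\le0}|Z_\alpha|\ge c_0,\qquad a\ge c_0.\tag{3.1}$$
Implicit constants may depend on $K,c_0,g,\gamma$.

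Sobolev embedding, Moser's estimates, (2.1) and (2.11) give the following bounds.

- $\zeta,\rho,\rho^\pm$ are $O(N_s)$ in $H^s$, $O(B)$ in $\mathcal C^{1/4}$ and $O(1)$ in $\mathcal C^{1/8}$.
- $v,W,b^\pm,a_0$ are $O(N_s)$ in $H^{s+1/2}$, $O(B)$ in $\mathcal C^{3/4}$ and $O(1)$ in $\mathcal C^{5/8}$.
- $a$ is $O(N_s)$ in $H^s$ and $O(BN_s)$ in $H^{s+1/4}$. It is $O(1)$ in $C^{1/4}$, $O(B)$ in $C^{3/8}$ and $O(B^2)$ in $C^{1/2}$.

Since $\bar Z_\alpha$ is antiholomorphic, $\rho^-$ and $b^-$ control the solution through
$$\zeta-1=P(\rho^-\bar Z_\alpha),\qquad v=P(b^-\bar Z_\alpha).\tag{3.2}$$

By (2.5) and (2.12),
$$M:=2\operatorname{Re}(v_\alpha\bar\zeta)-b_\alpha=2\operatorname{Im}\langle v,\bar\zeta\rangle,\qquad\|M\|_\infty\lesssim B^2.$$
Put $e=-\frac{i\gamma}2(V-b)$. From (1.1) and $V=v+\frac{i\gamma}2\bar W$ we obtain
$$\begin{gathered}D_tv=i(g-a\zeta)+e,\qquad D_t\zeta=\rho v_\alpha-M\zeta+\tfrac{i\gamma}2\zeta(1-\zeta),\\ D_t\rho=\rho\,(b_\alpha-M+\gamma\operatorname{Im}\zeta).\end{gathered}\tag{3.3}$$

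Apply (2.9) to $b^-=P(v\bar\zeta)$. This gives
$$PD_tb^-=-iP(a\rho)+P(v\chi)+J,\qquad J=P(e\bar\zeta)-iP\langle v,b^-,\bar\zeta\rangle,\tag{3.4}$$
where $\chi=D_t\bar\zeta-i\langle b,\bar\zeta\rangle$ is antiholomorphic. We claim that
$$\|S_\mu\chi-\rho S_\mu\bar v_\alpha\|_\infty\lesssim B^2,\qquad\|J\|_{H^{s+1/2}}\lesssim B^2N_s,\qquad\|P(v\chi)+J\|_{C^{1/2}}\lesssim B^3.\tag{3.5}$$

For the first bound, (3.3) and (2.12) give $\chi=\rho\bar v_\alpha+O(B^2)$. In $[S_\mu,\rho]\bar v_\alpha$, a block $v_\nu$ with $\nu\lesssim\mu$ contributes $O(B^2(\nu/\mu)^{1/4})$. A block with $\nu\gg\mu$ meets only blocks of $\rho$ of frequency comparable to $\nu$, and these terms sum by Cauchy–Schwarz.

For $J$, telescope the trilinear form in $v$ and $b^-$ only. After applying $P$, the $\mu$-th piece has spectrum in $[-4\mu,0]$. Now use (2.12), with the top argument in the role of $l$. The remaining terms are covered by (2.1), since $\|\chi\|_{C^{-1/4}}\lesssim B^2$.

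### The coordinate $x$

Define
$$x(t,\alpha)=\int_0^\alpha\frac a\rho\,d\alpha',\qquad\beta=D_tx .$$
In the coordinates $(t,x)$ we have $D_t=\partial_t+\beta\partial_x$ and $\rho\partial_\alpha=a\partial_x$.

The change of variable is bi-Lipschitz. It therefore preserves $H^\sigma$ for $0\le\sigma\le1$, and $C^\sigma,\mathcal C^\sigma$ for $0<\sigma<1$. The function $\alpha_x=\rho/a$ and its reciprocal are multipliers on $H^\sigma$ for $|\sigma|\le5/8$. Hence $H^\sigma$ is preserved for $-5/8\le\sigma\le13/8$. Since $\|\alpha_x\|_{C^{1/4}}\lesssim B$, Lemma 4 yields
$$\|\lambda^\sigma\Delta_\lambda^-f\|_{\ell^2L^2}\lesssim\|Pf\|_{H^\sigma}+B\|\bar Pf\|_{H^{\sigma-1/4}},\qquad0<\sigma\le1.\tag{3.6}$$

The next lemma is the reason for this choice of coordinate. While $b_\alpha$ is controlled only in $C^{-1/4}$, the function $\beta_x$ is controlled in $C^{1/4}$.

**Lemma 5.** We have $a\beta_x=\sum_\mu\Gamma^{(\mu)}$, where $\Gamma^{(\mu)}$ has $\alpha$-spectrum in $|\xi|\lesssim\mu$ and
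$$|\Gamma^{(\mu)}|\lesssim B^2\operatorname{Av}d_\mu,\qquad d_\mu=\mu^{1/2}(|v_\mu|+|b_\mu|+|W_\mu|)+B^{-1}\mu^{1/4}|a_\mu|+\mu^{-1/8}|\zeta_\mu| .$$
The last two terms are omitted for $\mu=1$. Consequently
$$\|\beta_x\|_\infty+\|D_ta\|_\infty\lesssim B^2,\qquad\|\beta_x\|_{C^{1/4}}\lesssim B^3,\qquad\|\beta_x\|_{H^s}\lesssim B^2N_s .$$

*Proof.* We have $\beta_x=D_t\log(a/\rho)+b_\alpha$. By (3.3),
$$a\beta_x=D_ta+aM-\gamma a\operatorname{Im}\zeta.$$
Compute $D_ta$ by (2.8). By (2.6) and (1.1),
$$2\operatorname{Re}\langle-ia\zeta,\bar v\rangle=-aM+2\operatorname{Im}[a,\bar v;\zeta],\qquad \operatorname{Re}D_tR=a\operatorname{Im}\zeta+\gamma\operatorname{Im}R.$$
So both $aM$ and $\gamma a\operatorname{Im}\zeta$ cancel, and
$$\begin{aligned}a\beta_x={}&2\operatorname{Im}[a,\bar v;\zeta]-2\operatorname{Re}[b,\bar v;v_\alpha]+2\operatorname{Re}\langle e,\bar v\rangle+\gamma^2\operatorname{Im}R\\&-\tfrac{\gamma^2}2\operatorname{Re}\big(\langle\bar V-b,\bar W\rangle-[b,\bar W;W_\alpha]\big).\end{aligned}$$
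Telescope this expression. The linear term is immediate, and the bilinear terms are covered by (2.11).

In the two terms of the form $[f,k;l']$, each truncated argument satisfies
$$|\delta S_\mu f|\lesssim B\mu^{1/8}|h|^{7/8},\qquad|S_\mu f'|\lesssim B\mu^{1/4}.$$
If $f$ or $k$ is on top, (2.10) with $r=1/8$ gives $B^2\mu^{1/2}$ times an average of the top block. If $l$ is on top, apply (2.7) first and obtain the same bound.

Consider $[a,\bar v;\zeta]$, regarding $\bar v$ as the top argument when $\mu=1$.

- If $\bar v$ is on top, use $|\delta S_\mu a|\lesssim B^2\mu^{3/8}|h|^{7/8}$ to get $B^2\mu^{1/2}\operatorname{Av}v_\mu$.
- If $a$ is on top, we get $B\mu^{1/4}\operatorname{Av}a_\mu$.
- If $\zeta$ is on top, apply (2.7) with $l=\partial^{-1}\zeta_\mu$ and use $\|a\|_{C^{3/8}}\lesssim B$. This gives $B^2\mu^{-1/8}\operatorname{Av}\zeta_\mu$.

The final assertions follow from $\|d_\mu\|_\infty\lesssim\min(\mu^{-1/8},B\mu^{-1/4})$ and $\|\mu^sd_\mu\|_{\ell^2L^2}\lesssim N_s$. ∎

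## 4. Scalar equations and the energy estimate

Let $\Lambda=|\partial_x|^{1/2}$, so that $\Lambda^2=i\partial_x$ on negative frequencies. For $\lambda\ge2$ put
$$p=\rho^-,\qquad q=\partial_xb^-,\qquad u_\lambda^\pm=\Delta_\lambda^-(p\pm i\Lambda^{-1}q),\qquad L_\pm=D_t\pm ia\Lambda .$$
The signs on $u_\lambda^\pm$ label the two directions of propagation.

**Proposition 6.** $\|\lambda^sL_\pm u_\lambda^\pm\|_{\ell^2L^2}\lesssim B^3N_s$.

*Proof.* **The equation for $p$.** Let $E_1=D_tp-aq=D_t\rho^--\rho b^-_\alpha$. Then
$$\bar PE_1=\bar P(b^+\rho^-_\alpha-\rho^+b^-_\alpha),$$
which is $O(BN_s)$ in $H^{s-1/4}$ by (2.1). By (2.5), its conjugate is $P\bar E_1=-2P\operatorname{Im}\langle b^-,\rho^+\rangle$. By (3.3), $E_1+\bar E_1=\rho(\gamma\operatorname{Im}\zeta-M)$. Hence
$$PE_1=P\Big(2\operatorname{Im}\big(\langle b^-,\rho^+\rangle-\rho\langle v,\bar\zeta\rangle\big)+\gamma\rho\operatorname{Im}\zeta\Big).$$
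Now $\langle b^-,\rho^+\rangle=\langle v\bar\zeta,\rho^+\rangle$ and $\langle v,\rho^+\rangle=\langle v,\zeta\bar\zeta\rangle$. Two applications of (2.6) give
$$\langle b^-,\rho^+\rangle-\rho\langle v,\bar\zeta\rangle=\bar\zeta\langle v,\zeta,\bar\zeta\rangle+\langle v,\bar\zeta,\rho^+\rangle .$$
Both trilinear forms are $O(B^2)$ in $L^\infty$ by (2.12). Telescope them. If $v$ is on top, the piece has $L^2$ norm
$$\lesssim B^2\int\|\delta v_\mu\|_2|h|^{-3/2}dh\lesssim B^2\mu^{1/2}\|v_\mu\|_2.$$
Otherwise use (2.12). Thus $\|PE_1\|_{H^s}\lesssim B^2N_s$, and (3.6) gives
$$\|\lambda^s\Delta^-_\lambda(D_tp-aq)\|_{\ell^2L^2}\lesssim B^2N_s.\tag{4.1}$$

**The equation for $q$.** We have
$$(D_t+\beta_x)q+iap_x=\alpha_xE_2,\qquad E_2=\partial_\alpha D_tb^-+ia\rho^-_\alpha.$$
Write $\equiv$ for equality up to $O(B^2N_s)$ in $H^{s-1/2}$. By (2.1), $P(a\rho_\alpha^+)\equiv0$. With (3.4) and (3.5), this gives
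$$\bar PE_2\equiv k_\alpha,\quad k:=\bar P(b^+b^-_\alpha),\qquad PE_2\equiv\partial_\alpha P(v\chi)-iP(\rho a_\alpha).$$

We show that $PE_2\equiv0$. Let $Q_\lambda$ be the negative-frequency block in $\alpha$, and $\tilde Q_\lambda=\lambda^{-1}\partial_\alpha Q_\lambda$. By (2.3) with $r=1/4$ and $r'=1/2$, we may replace $Q_\lambda(\rho a_\alpha)$ by $\rho Q_\lambda a_\alpha$. Also $iPa=P(v\bar v_\alpha)+iPa_0$, and $a_0$ is acceptable. What remains is $\lambda$ times
$$\tilde Q_\lambda(v\chi)-\rho\tilde Q_\lambda(v\bar v_\alpha)=\sum_{\mu\gtrsim\lambda}\Big(\tilde Q_\lambda\big(v_\mu(S_{4\mu}\chi-\rho S_{4\mu}\bar v_\alpha)\big)+[\tilde Q_\lambda,\rho](v_\mu S_{4\mu}\bar v_\alpha)\Big).$$
By (3.5) and (2.2), this has $L^2$ norm $\lesssim B^2\sum_{\mu\gtrsim\lambda}(\mu/\lambda)^{1/4}\|v_\mu\|_2$, which suffices.

Thus $E_2\equiv k_\alpha$. By (2.1), $k_\alpha$ is $O(BN_s)$ in $H^{s-3/4}$ and $O(B^2)$ in $C^{-1/2}$. So $\alpha_xk_\alpha$ is $O(BN_s)$ in $H^{s-3/4}$, and $P(\alpha_xk_\alpha)\equiv0$ by (2.1). Moreover
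$$\|\beta_xq\|_{H^{s-1/2}}\lesssim\|\beta_x\|_\infty\|q\|_{H^{s-1/2}}+\|\beta_x\|_{H^s}\|q\|_{C^{-1/2}}\lesssim B^2N_s.$$
Now (3.6) gives
$$\|\lambda^{s-1/2}\Delta_\lambda^-(D_tq+iap_x)\|_{\ell^2L^2}\lesssim B^2N_s.\tag{4.2}$$

**Diagonalization.** Commute $\Delta_\lambda^-$ through (4.1), and $\lambda^{1/2}\Lambda^{-1}\Delta_\lambda^-$ through (4.2). For $\beta$ use (2.4). For $a$ use (2.3) with $r=1/2$, taking $r'=1/4$ and $r'=3/4$ respectively. We find that
$$D_t\Delta_\lambda^-p-a\Delta_\lambda^-q\qquad\text{and}\qquad D_t\Lambda^{-1}\Delta_\lambda^-q+a\Lambda\Delta_\lambda^-p$$
satisfy the required bound. The first plus $\pm i$ times the second is $L_\pm u_\lambda^\pm$. ∎

By (2.2) and Lemma 5, any $u$ localized at a dyadic $x$-frequency satisfies
$$\Big|\frac d{dt}\|u\|_2\Big|\lesssim B^2\|u\|_2+\|L_\pm u\|_2.\tag{4.3}$$

**Proposition 7.** Let $\mathcal E_s=1+\sum_\pm\|\lambda^su_\lambda^\pm\|_{\ell^2L^2}$. Then
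$$C_1^{-1}N_s\le\mathcal E_s\le C_1N_s,\qquad \frac d{dt}\mathcal E_s\lesssim B^3\mathcal E_s.$$
The constant $C_1$ depends on $c_0$ and on a bound for $N_{9/16}$, but not on $K$.

*Proof.* The differential inequality follows from the equivalence, (4.3) and Proposition 6.

For the equivalence we use only that $\alpha_x$ is bounded in $H^{9/16}\subset C^{1/16}$. This is enough for the change of variable to preserve $H^\sigma$ for $0\le\sigma\le3/2$. By (3.2) and (2.1),
$$N_s\approx1+\|p\|_{H^s}+\|q\|_{H^{s-1/2}},$$
which gives the upper bound for $\mathcal E_s$.

For the lower bound we must control the positive $x$-frequencies. By (2.1),
$$\|\bar Pq\|_{H^{s-1/2}}\lesssim\|\alpha_x\|_{H^{9/16}}\|b_\alpha^-\|_{C^{s-17/16}}\lesssim\|q\|_{H^{s-9/16}}.$$
Lemma 4 with $r=1/16$ then gives
$$\|p\|_{H^s}+\|q\|_{H^{s-1/2}}\lesssim\mathcal E_s+\|p\|_{H^{s-1/16}}+\|q\|_{H^{s-9/16}}.$$
The last two terms are absorbed by interpolation with $\|p\|_2+\|q\|_2\lesssim1$. ∎

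## 5. The linearized equation

A dot denotes the derivative along a smooth family of solutions.

**Proposition 8.** $\|\dot U(t)\|_{X^{-9/8}}\lesssim\exp\big(C\int_0^tB^3\big)\|\dot U(0)\|_{X^{-9/8}}$.

*Proof.* **Good unknowns.** Define real functions $n$ and $\psi$, the latter modulo constants, by
$$n=\operatorname{Im}(\dot W\bar Z_\alpha),\qquad2\psi^-_\alpha=\dot RZ_\alpha-R_\alpha\dot W.$$
Then $\dot W=2iZ_\alpha P(\rho n)$. The multiplier property of $H^{5/8}$ and the inclusion $H^{1/8}\cdot H^{-1/8}\subset H^{-5/8}$ show that
$$\mathcal N:=\|n\|_{H^{-1/8}}+\|\psi_\alpha\|_{H^{-5/8}}\approx\|\dot U\|_{X^{-9/8}}.$$

Put $\Omega=\dot VZ_\alpha-\dot WV_\alpha=2\psi_\alpha^-+\gamma n$. Differentiating (1.1) along the family gives
$$(D_t+b_\alpha)n=-\operatorname{Im}\Omega,\qquad(D_t+b_\alpha)\Omega=-i\dot a+i(a\zeta\dot W)_\alpha+2i\operatorname{Im}(\dot V\bar V_\alpha).$$
Taking the real part of the second identity, we obtain
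$$(D_t+b_\alpha)n=i(\psi^--\psi^+)_\alpha,\qquad D_t\psi+a\rho n=-i\gamma(\psi^--\psi^+).\tag{5.1}$$

**Normal form.** In this section put
$$G=P(b^-n^+),\qquad p=\psi^-+iG,\qquad q=\alpha_xn^-.$$
By (2.1), $\|G\|_{H^{5/8}}\lesssim B\mathcal N$ and $\|G\|_{H^{3/8}}\lesssim\|n\|_{H^{-1/4}}$.

Projecting the first equation in (5.1) gives $(D_t+b_\alpha)n^-=ip_\alpha+\bar G_\alpha$, that is,
$$(D_t+\beta_x)q-ip_x=\bar G_x.\tag{5.2}$$
The conjugate equation and (2.5) yield $D_tn^+-i\langle b,n^+\rangle=-b_\alpha^+n^+-i\bar p_\alpha$.

Let $E=D_tp+a^2q=D_tp+a\rho n^-$. Using (5.1) for $\psi^-$ and (2.9) for $G$, we find
$$PE=P\big((iD_tb^--a\rho)n^+\big)-iP\big(b^-(\bar G_\alpha+b_\alpha^+n^+)\big)+P\langle b^-,b^-,n^+\rangle-i\gamma\psi^-,$$
$$\bar PE=\bar P(b^+p_\alpha+a\rho n^-).$$
By (2.1), $\|\bar PE\|_{H^{1/8}}\lesssim B\mathcal N$. Each term of $PE$ is $O(B^3\mathcal N)$ in $H^{3/8}$:

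- For the first, (3.4) and (3.5) give $\|P(iD_tb^--a\rho)\|_{C^{1/2}}\lesssim B^3$, and (2.1) applies.
- In the second, $\bar G_\alpha+b_\alpha^+n^+$ is $O(B^2\mathcal N)$ in $H^{-3/8}$, because the frequencies of two antiholomorphic factors cannot cancel. Again (2.1) applies.
- In the third, telescope in $b^-$. Under $P$ we may replace $n^+$ by $S_{4\mu}n^+$, so the $\mu$-th piece has $L^2$ norm $\lesssim B^2\mu^{-1/2}\|S_{4\mu}n^+\|_2$.
- The fourth is immediate, except for its lowest block. That block enters the left side of (3.6) only through its derivative.

**Energy.** Apply (3.6) to $E$ with $\sigma=3/8$, and to $\bar G$ with $\sigma=7/8$. Note that $\|\beta_xq\|_{H^{-1/8}}\lesssim B^3\mathcal N$. After commuting by (2.3) and (2.4), we get
$$\|\lambda^{3/8}(D_t\Delta_\lambda^-p+a^2\Delta_\lambda^-q)\|_{\ell^2L^2}+\|\lambda^{-1/8}(D_t\Delta_\lambda^-q-\Lambda^2\Delta_\lambda^-p)\|_{\ell^2L^2}\lesssim B^3\mathcal N.$$
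Define
$$\mathcal E^2=\|(n,\psi_\alpha)\|_{H^{-2}}^2+\sum_{\lambda\ge2}\lambda^{-1/4}\int\big(|\Lambda\Delta_\lambda^-p|^2+a^2|\Delta_\lambda^-q|^2\big)dx .$$
The principal terms cancel in the derivative of the sum. Lemma 5 and (2.2) control the rest. By (5.1), $\|\partial_t(n,\psi_\alpha)\|_{H^{-2}}\lesssim\mathcal N$. Hence $\frac d{dt}\mathcal E^2\lesssim B^3\mathcal N^2$.

Clearly $\mathcal E\lesssim\mathcal N$. Conversely, apply Lemma 4 with $r=1/8$ to the holomorphic functions $p$ and $\partial_\alpha^{-1}n^-$, whose $x$-derivatives are $p_x$ and $q$. This gives
$$\mathcal N\lesssim\mathcal E+\|n\|_{H^{-1/4}}+\|\psi_\alpha\|_{H^{-3/4}}.$$
By interpolation $\mathcal N\lesssim\mathcal E$, and Gronwall's inequality finishes the proof. ∎

## 6. The Strichartz estimate

**Proposition 9.** There is $C_2=C_2(K,c_0)$ with the following property. For every $K_0$ there is $T_0>0$ such that, if $T\le T_0$ and $\|B\|_{L^4(0,T)}\le K_0$, then $\|B\|_{L^4(0,T)}\le C_2$.

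Implicit constants in this section do not depend on $K_0$. We take $T$ so small that
$$\eta:=\int_0^TB^3\,dt\le T^{1/4}K_0^3\ll1.$$
Let $c_\lambda=\sum_\pm\big(\|u_\lambda^\pm\|_{L^\infty L^2}+\|L_\pm u_\lambda^\pm\|_{L^1L^2}\big)$. Proposition 6, (4.3) and Minkowski's inequality give $\|\lambda^{5/8}c_\lambda\|_{\ell^2}\lesssim1$. By (3.2), and by Lemma 4 with $r=1/8$,
$$B\lesssim1+\|\rho^-\|_{\mathcal C^{1/4}}+\|b^-\|_{\mathcal C^{3/4}}\lesssim1+\sum_\pm\|\lambda^{1/4}u_\lambda^\pm\|_{\ell^2L^\infty}.$$
It therefore suffices to prove
$$\|u_\lambda^\pm\|_{L^4L^\infty}\lesssim\lambda^{3/8}c_\lambda.\tag{6.1}$$
For $\lambda\le T^{-2}$ this is Bernstein's inequality. Fix $\lambda>T^{-2}$ and a sign, and write $L=L_\pm$.

### Step 1. A bilinear estimate

A *test wave* is a function $w\in C_tL^2$ with $x$-spectrum in $[-4\lambda,-\lambda/4]$ and $Lw\in L^1L^2$. Put
$$[w]^2=\|w\|_{L^\infty L^2}^2+\|w\,Lw\|_{L^1L^1}.$$
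The letter $F$ denotes a nonnegative function, possibly different at each occurrence, such that
$$\iint(\kappa_\ell*F^2)\,|w|^2\,dx\,dt\le[w]^2\quad\text{for all }\ell\ge0\text{ and all test waves }w.\tag{6.2}$$
This class is stable under averages and convex combinations, both of $F$ and of $F^2$. It contains every nonnegative function of $t$ alone with $L^2$ norm at most one. In particular it contains $B$.

We claim that, for a small constant $c$ and either sign,
$$|u_\mu^\pm|\lesssim\mu^{-3/8}F\qquad(2\le\mu\le c\lambda).\tag{6.3}$$

Let $u=u_\mu^\pm$ and $m=\operatorname{Re}(\bar u\Lambda u)$. Then $|m|\lesssim\mu^{1/2}\kappa_{1/\mu}*|u|^2$. Since $\Lambda^2u=iu_x$, the principal part of $D_tm$ is $\pm\frac a2\partial_x|u|^2$. The function $\tilde a=\kappa_{1/\mu}*a$ satisfies $\tilde a\ge c_0$ and $\mu|a-\tilde a|+|\tilde a_x|\lesssim B^2\mu^{1/2}$. With (2.2), we obtain
$$\partial_tm+\partial_x\big(\beta m\mp\tfrac12\tilde a|u|^2\big)=r_1,\qquad\|m\|_{L^\infty L^1}+\|r_1\|_{L^1L^1}\lesssim\mu^{1/2}c_\mu^2\lesssim\mu^{-3/4}.$$

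For a test wave, $2\operatorname{Re}(i\bar w\Lambda w)$ is the $x$-derivative of a bilinear form with symbol $-(|\xi|^{1/2}+|\xi'|^{1/2})^{-1}$. Smoothing $a$ at scale $1/\lambda$, we get in the same way
$$\partial_t|w|^2+\partial_x(\beta|w|^2+j)=r_2,\qquad|j|\lesssim\lambda^{-1/2}\kappa_{1/\lambda}*|w|^2,\qquad\|r_2\|_{L^1L^1}\lesssim[w]^2 .$$

Let $\ell\ge1/\mu$, and let $\Theta$ be the primitive of $\kappa_\ell$ with values in $[0,1]$. Differentiate
$$\iint\Theta(x-y)\,m(x)\,|w(y)|^2\,dx\,dy$$
in time and integrate over $[0,T]$. The transport terms combine into the kernel $\kappa_\ell(x-y)(\beta(x)-\beta(y))=O(B^2)$. Also $\kappa_\ell*\kappa_{1/\mu}*\kappa_{1/\lambda}\le3\kappa_\ell$. So $I=\iint(\kappa_\ell*|u|^2)|w|^2dx\,dt$ satisfies
$$I\lesssim\mu^{-3/4}[w]^2+(\mu/\lambda)^{1/2}I.$$
The last term is absorbed if $c$ is small. The case $\ell<1/\mu$ follows from $|u|^2\lesssim\kappa_{1/\mu}*|u|^2$. This proves (6.3).

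### Step 2. Pointwise bounds for the coefficients

By (6.3), $|\Delta_\mu^-b^-|\lesssim\mu^{-7/8}F$ for $\mu\le c\lambda$. By Lemma 4, $|\Delta^+_\mu b^-|\lesssim B\mu^{-7/8}$. The derivatives obey the same bounds with an extra factor $\mu$. The $x$-frequencies above $c\lambda$ contribute $O(B\lambda^{-3/4})$ to $b^-$. Taking blocks in $\alpha$, we get
$$|b^-_\nu|+|v_\nu|\lesssim\nu^{-7/8}F+B\max(\nu,\lambda)^{-3/4}.\tag{6.4}$$
For $v$ we used (3.2). Only frequencies $\gtrsim\nu$ of $b^-$ contribute to $v_\nu$, so (2.2) gives $v_\nu=\bar Z_\alpha b^-_\nu+O(B\nu^{-7/8})$.

Put
$$\theta_\mu=\mu^{-3/8}F+B\mu^{1/4}\max(\mu,\lambda)^{-1/2}.$$
By (2.11), $|a_\mu|\lesssim B\sum_{\nu\gtrsim\mu}\nu^{1/4}\operatorname{Av}v_\nu+B\mu^{-3/4}$. Together with (6.4), this shows that $d_\mu\lesssim\theta_\mu$. Lemma 5 then gives
$$|\Delta_\nu(a\beta_x)|\lesssim B^2\sum_\mu\min(1,\mu/\nu)\,\theta_\mu.$$
The commutator $[\Delta_\nu,a]\beta_x$ is $O(B^3\nu^{-3/8})$. Therefore
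$$|\Delta_\nu\beta_x|\lesssim B^2\nu^{-3/8}F+B^3\lambda^{-1/4}.\tag{6.5}$$

For $a$ we use (6.4) on both factors. Cauchy–Schwarz and (2.10), with $j=2$ and $r=15/16$, $1/16$, give
$$|\langle v_\nu,\bar v_\mu\rangle|\lesssim(\nu/\mu)^{7/16}\theta_\nu\theta_\mu\qquad(\nu\le\mu).$$
Since $7/16>3/8$, summation in $\nu$ gives $|\langle v,\bar v\rangle^{(\mu)}|\lesssim\theta_\mu^2$. Let $S^x_\nu$ be the frequency truncation in $x$. Summing $\min(1,\mu/\nu)\theta_\mu^2$ over $\mu$ and adding the contribution of $a_0$, we find
$$|a-S_\nu^xa|\lesssim\nu^{-3/4}F^2+B^2\lambda^{-1/2}.\tag{6.6}$$

### Step 3. Splitting the coefficients

Let $\epsilon>0$. We claim that for small $T$ there are real functions $\beta^\circ$ and $a^\circ\approx1$ such that
$$\lambda|\beta-\beta^\circ|+\lambda^{1/2}|a-a^\circ|\lesssim\epsilon F^2,\tag{6.7}$$
$$|\beta_x^\circ|+\lambda^{-1/2}|a_x^\circ|\lesssim B^3,\qquad\lambda|\partial_x^j\beta^\circ|+\lambda^{1/2}|\partial_x^ja^\circ|\le C_{j,\epsilon}B^4\lambda^{3j/4}\quad(j\ge2).\tag{6.8}$$

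Choose $A$ with $A^{-3/8}=\epsilon$, and a dyadic $\nu_0\approx A\lambda^{2/3}$. For small $T$ we have $\nu_0\le\lambda^{3/4}$.

Put $a^\circ=S^x_{\nu_0}a$. It satisfies (6.8) because $\|a\|_{C^{1/2}}\lesssim B^2$. By (6.6),
$$\lambda^{1/2}|a-a^\circ|\lesssim\epsilon^2F^2+B^2.$$

Similarly, $S^x_{\nu_0}\beta$ satisfies (6.8) because $\|\beta_x\|_{C^{1/4}}\lesssim B^3$. The blocks with $\nu_0<\nu\le\lambda^{3/4}$ are split by size. Put $\epsilon_\nu=\lambda^{1/4}\nu^{-3/8}$, so that $\sum_{\nu>\nu_0}\epsilon_\nu\lesssim\epsilon$. By (6.5) and the arithmetic–geometric mean inequality,
$$|\Delta_\nu\beta_x|\le C\tau_\nu+C\epsilon_\nu\nu\lambda^{-1}F^2,\qquad\tau_\nu=\epsilon_\nu\lambda^{1/2}\nu^{-1}B^4+B^3\lambda^{-1/4}.$$
Let $m_\nu$ equal $\Delta_\nu\beta_x$ where $|\Delta_\nu\beta_x|\le2C\tau_\nu$, and zero elsewhere. Then
$$|m_\nu|\lesssim\min(\tau_\nu,B^3\nu^{-1/4}),\qquad|\Delta_\nu\beta_x-m_\nu|\lesssim\epsilon_\nu\nu\lambda^{-1}F^2.$$
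Let $\tilde\Delta_\nu$ be a slightly wider block with even symbol, and define
$$\beta^\circ=S^x_{\nu_0}\beta+\sum_{\nu_0<\nu\le\lambda^{3/4}}\partial_x^{-1}\tilde\Delta_\nu m_\nu .$$
On this range $\sum\nu\tau_\nu\lesssim\lambda^{1/2}B^4$, so (6.8) holds. Using (6.5) directly for $\nu>\lambda^{3/4}$, we get
$$\lambda|\beta-\beta^\circ|\lesssim\epsilon F^2+\lambda^{-1/32}(B^4+F^2)+B^3.$$
For small $T$ we have $\lambda^{-1/32}\le\epsilon$, and $\lambda^{-1/32}B^4+B^3$ has time integral at most $\epsilon$. This function of $t$ is then of the form $\epsilon F^2$, which proves (6.7).

### Step 4. Dispersion for the smoothed flow

Let $\mathsf D=-i\partial_x$. Let $\omega(\xi)=\pm|\xi|^{1/2}\phi(\xi/\lambda)$, where $\phi\in C_c^\infty(-\infty,0)$ is real and equals $1$ on $[-16,-1/16]$. Put
$$\mathsf h=\beta^\circ\xi+a^\circ\omega(\xi),\qquad L^\circ=\partial_t+i\operatorname{Op}\mathsf h,$$
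where $\operatorname{Op}(c(x)k(\xi))=\frac12(c\,k(\mathsf D)+k(\mathsf D)\,c)$. The propagator $\mathsf S(t,t')$ of $L^\circ$ is unitary.

Let $\Pi$ be a smooth real multiplier equal to $1$ on $[-2\lambda,-\lambda/2]$ and supported in $[-4\lambda,-\lambda/4]$. We claim that
$$\|\Pi\mathsf S(t,t')\Pi\|_{L^1\to L^\infty}\lesssim\lambda^{3/4}|t-t'|^{-1/2}.\tag{6.9}$$

Put $\tau=|t-t'|$ and $d=\tau^{1/2}\lambda^{-3/4}$, so that the claimed bound is $d^{-1}$. If $d\lambda\lesssim1$, it is Bernstein's inequality. Assume $d\lambda\gg1$. By (6.8),
$$\Big|\int_{t'}^t\sup_{x,\ |\xi|\lesssim\lambda}\big|(d\partial_x)^j(d^{-1}\partial_\xi)^k\mathsf h\big|\,dt''\Big|\lesssim\begin{cases}C_{j,\epsilon}\,\tau K_0^4,&j\ge2,\\ \eta,&j=1,\ k\ge1,\\ 1,&j=0,\ k\ge2.\end{cases}\tag{6.10}$$
Only finitely many $j,k$ are used. We take $T$ so small that the first two bounds are small.

Decompose $\Pi\delta_{x_0}$ by a smooth partition of unity in frequency at scale $1/d$. The pieces are
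$$\varphi_n=d^{-1}e^{i\xi_n(x-x_0)}\tilde\varphi_n\big((x-x_0)/d\big),\qquad\xi_n=n/d\in[-5\lambda,-\lambda/5],$$
with $\tilde\varphi_n$ bounded in the Schwartz class. Let $(x_n(\cdot),\xi_n(\cdot))$ be the Hamilton trajectory of $\mathsf h$ starting from $(x_0,\xi_n)$ at time $t'$.

*The trajectories separate.* Frequencies change by $O(\eta\lambda)$. So along the trajectories $d^{-2}\mathsf h_{\xi\xi}$ has fixed sign and size $\approx\tau^{-1}$. The rescaled variations $(y,z)=(\delta x/d,\ d\,\delta\xi)$ solve
$$y'=\mathsf h_{x\xi}y+d^{-2}\mathsf h_{\xi\xi}z,\qquad z'=-d^2\mathsf h_{xx}y-\mathsf h_{x\xi}z .$$
Start from $(0,1)$. By (6.10), $z$ stays close to $1$, and $y(t)$ has fixed sign and size $\approx1$. Hence $|x_n(t)-x_{n'}(t)|\gtrsim d|n-n'|$.

*The packets stay localized.* Let $\mathsf X_1=(x-x_n(\cdot))/d$ and $\mathsf X_2=d(\mathsf D-\xi_n(\cdot))$. Then
$$[L^\circ,\mathsf X_1]=d^{-1}\big(\operatorname{Op}\mathsf h_\xi-\mathsf h_\xi(x_n,\xi_n)\big),\qquad[L^\circ,\mathsf X_2]=-d\big(\operatorname{Op}\mathsf h_x-\mathsf h_x(x_n,\xi_n)\big).$$
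Apply Taylor's formula to each factor. For the one term that is unbounded in $\xi$, write
$$\beta^\circ_x\mathsf D-\beta_x^\circ(x_n)\xi_n=\beta_x^\circ(\mathsf D-\xi_n)+\xi_n(\beta_x^\circ-\beta^\circ_x(x_n)).$$
Both commutators take the form $O_1\mathsf X_1+O_2\mathsf X_2+O_3$, where the $O_i$ are finite sums of products of multiplication operators and Fourier multipliers. The bounds (6.10) hold for each term of $\mathsf h$ separately. They show that the $O_i$, and their iterated commutators with $\mathsf X_1,\mathsf X_2$, have $L^2$ operator norms with time integral $O(1)$.

Gronwall's inequality now gives $\|\mathsf X_1^j\mathsf X_2^k\mathsf S(t,t')\varphi_n\|_2\lesssim d^{-1/2}$ for $j+k\le3$. By Sobolev embedding,
$$|\mathsf S(t,t')\varphi_n|\lesssim d^{-1}\big(1+|x-x_n(t)|/d\big)^{-2}.$$
Summing over $n$ proves (6.9). The $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality then give
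$$\|\Pi\mathsf S(t,0)w_0\|_{L^4L^\infty}\lesssim\lambda^{3/8}\|w_0\|_2.\tag{6.11}$$

### Step 5. Return to $L$

Fix the function $F$ in (6.7), and put
$$\mathcal Rw=(\beta-\beta^\circ)w_x\pm i(a-a^\circ)\Lambda w.$$
For a test wave, $|\mathcal Rw|\lesssim\epsilon F^2\,\kappa_{1/\lambda}*|w|$. So by (6.2),
$$\mathcal Rw=FG\quad\text{with}\quad\|G\|_{L^2L^2}\lesssim\epsilon[w].\tag{6.12}$$
By (6.8), $\|(L-L^\circ-\mathcal R)w\|_2\lesssim B^3\|w\|_2$ for test waves, and $\|[L^\circ,\Pi]\|_{L^2\to L^2}\lesssim B^3$.

Take $w=\Pi\mathsf S(t,0)w_0$. It is a test wave because $\beta-\beta^\circ$ and $a-a^\circ$ are bounded. The preceding bounds give $[w]^2\lesssim\|w_0\|_2^2+\epsilon[w]^2$. Fix $\epsilon$ small, depending only on $K$ and $c_0$. Then
$$\|F\,\Pi\mathsf S(t,0)w_0\|_{L^2L^2}\lesssim\|w_0\|_2 .$$
Compose the adjoint of this bound with (6.11). Since $2<4$, the Christ–Kiselev lemma [CK] allows us to restrict the time integral to $t'<t$:
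$$\Big\|\int_0^t\Pi\mathsf S(t,t')\Pi(FG)(t')\,dt'\Big\|_{L^4L^\infty}\lesssim\lambda^{3/8}\|G\|_{L^2L^2}.\tag{6.13}$$

Finally, $u=u_\lambda^\pm$ is a test wave with $u=\Pi u$ and $[u]\lesssim c_\lambda$. It solves $L^\circ u=f-\Pi\mathcal Ru$ with $\|f\|_{L^1L^2}\lesssim c_\lambda$. Duhamel's formula and (6.11)–(6.13) give (6.1). This proves Proposition 9. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

**Uniform bounds.** Choose a ball $\mathcal U_0$ around $U_*$ on which $N_{5/8}\le K_*$ and both infima are at least $2c_0$. Let $C_1\ge1$ be the constant of Proposition 7 for $N_{9/16}\le K_*+1$. Put $K=4C_1^2K_*$ and $K_0=2C_2(K,c_0)$.

Take smooth data in $\mathcal U_0$. Consider an interval $[0,T']\subset[0,T]$ on which the solution exists, (3.1) holds and $\|B\|_{L^4}\le K_0$. If $T$ is small, each of these bounds improves.

- By (1.1), $\|\partial_tU\|_{L^2}\lesssim1$. By interpolation, $U(t)-U(0)$ is small in $X^{9/16}$. So $N_{9/16}\le K_*+1$, and both infima exceed $3c_0/2$.
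- Proposition 7 then gives $N_{5/8}\le K/2$.
- Proposition 9 gives $\|B\|_{L^4}\le K_0/2$.

Proposition 7 also gives
$$N_1(t)\lesssim N_1(0).\tag{7.1}$$
By continuity and the continuation criterion, the solution exists on $[0,T]$ with these bounds.

**The limit.** Integrating Proposition 8 along segments in $\mathcal U_0$ gives (c) for smooth data. The solution map therefore extends to a map $\Phi$ on $\mathcal U_0$ that is continuous into $C_tX^\sigma$ for every $\sigma<5/8$. Convergence in $X^{9/16}$ suffices to pass to the limit in (1.1). The bounds (b), (c) and (7.1) persist by lower semicontinuity.

**Strong continuity.** We use the usual frequency envelope argument. Let $\mathcal U$ be the concentric ball of half the radius. For $U_0\in\mathcal U\cap X^s$ and large $k$, put
$$U^k=\Phi(S_{2^k}U_0),\qquad e_k=2^{-k(1-s)}\big(1+\|S_{2^{k+1}}U_0\|_{X^1}\big).$$
Since $s<1$, the sequence $(e_k)$ lies in $\ell^2$, with uniformly small tails on compact subsets of $X^s$. By (7.1) and (c),
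$$\|U^{k+1}-U^k\|_{L^\infty X^1}\lesssim2^{k(1-s)}e_k,\qquad\|U^{k+1}-U^k\|_{L^\infty X^{-9/8}}\lesssim2^{-k(s+9/8)}e_k .$$
So the block of $U^{k+1}-U^k$ at frequency $2^j$ has $X^s$ norm $\lesssim2^{-(1-s)|j-k|}e_k$. Hence
$$\|\Phi(U_0)-U^k\|_{L^\infty X^s}^2\lesssim\sum_{j\ge k}e_j^2.$$
Each map $U_0\mapsto U^k$ is continuous into $C_tX^s$, by interpolation between (c) and (7.1). These maps converge to $\Phi$ uniformly on compact sets. This proves (a) and the theorem. ∎

### Proof of Corollary 3

For $\gamma=0$ the equations are invariant under
$$U^\lambda(t,\alpha)=\big(\lambda^{-1}W,\ \lambda^{-1/2}R\big)(\lambda^{1/2}t,\lambda\alpha).$$
For $\lambda\ge1$ we have $\|U^\lambda(0)\|_{X^{5/8}}\le\lambda^{1/8}\epsilon$. Take $\lambda=(c/\epsilon)^8$, with $c$ so small that the rescaled data are uniformly admissible. By Theorem 1, $U^\lambda$ exists for a time $T\gtrsim1$. So $U$ exists for the time $\lambda^{1/2}T\gtrsim\epsilon^{-4}$. ∎

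### Proof of Theorem 2

Let $Q$ be the complex potential, defined by $Q_\alpha=RZ_\alpha$. We use the following result of Ifrim–Tataru [IT2, Theorem 4].

**NLS approximation.** There are nonzero real constants $k_1,k_2$ with the following property. Let $u$ solve $iu_t+k_1u_{xx}=k_2|u|^2u$ with $H^3$ data, and put
$$y=\epsilon e^{i(t-\alpha)}u\big(\epsilon^2t,\epsilon(\alpha-t/2)\big).$$
Suppose that at $t=0$ we have $(W,Q)=(y,y)+O(\epsilon^{3/2})$ in $L^2\times\dot H^{1/2}$, and $(W_\alpha,R)=(y_\alpha,y_\alpha)+O(\epsilon^{3/2})$ in $H^1\times H^{3/2}$. Then for small $\epsilon$ the solution exists up to time $\epsilon^{-2}$, stays small in $X^1$, and satisfies $\|W-y\|_{L^2}=O(\epsilon^{5/4})$.

The time-one map of this NLS is not globally Lipschitz on $L^2$. This follows from the small dispersion argument of [CCT]. Fix a nonzero Schwartz function $\phi$ with compact spectrum, and take data $A\phi(\nu x)$, with real parameters $A,\nu>0$. As $\nu\to0$, Gronwall's inequality in $H^1$ shows that
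$$u(1,x/\nu)\to A\phi\, e^{-ik_2A^2|\phi|^2}.$$
The $A$-derivative of the limit has $L^2$ norm $\gtrsim A^2$. So for each $j$ there are solutions $u,u'$, with distinct Schwartz data of compact spectrum, such that
$$\|u(1)-u'(1)\|_2\ge j\,\|u(0)-u'(0)\|_2.$$

Let $U,U'$ be the water waves with data $(y,y_\alpha)(0)$ and $(y',y'_\alpha)(0)$. The approximation theorem applies, because $Q-y=\partial_\alpha^{-1}(y_\alpha^2)=O(\epsilon^{3/2})$ at $t=0$.

Since $s<5/8$, we can choose $\vartheta$ with $\max(0,2s-1)<\vartheta<1/4$. Put $\epsilon=\lambda^{-\vartheta}$ and rescale by $\lambda$ as above. As $\lambda\to\infty$, the rescaled data have $X^s$ norm $O(\lambda^{s-1/2}\epsilon^{1/2})\to0$. The rescaled final time is $\lambda^{-1/2}\epsilon^{-2}\to0$.

The initial difference has spectrum near $-\lambda$, so its $X^\sigma$ norm is
$$\lesssim_\sigma\lambda^{\sigma-1/2}\epsilon^{1/2}\|u(0)-u'(0)\|_2.$$
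At the final time, restrict the first component to the frequencies $[-2\lambda,-\lambda/2]$. The difference has $X^\sigma$ norm
$$\gtrsim_\sigma\lambda^{\sigma-1/2}\epsilon^{1/2}\big(\|u(1)-u'(1)\|_2-o(1)\big).$$
For $\lambda=\lambda_j$ large enough, the ratio is $\gtrsim_\sigma j$. ∎
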